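\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\title{The exact stability exponent in inverse problems for the heat equation and the space--time fractional diffusion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A closed Riemannian manifold is determined by diffusion experiments carried out in a small ball. We find how accurately it is determined when the data contain an error $\eps$. Among manifolds of bounded geometry with $m-2$ bounded derivatives of the Ricci tensor, $m\ge4$, the worst possible error in the Lipschitz distance is $|\log\eps|^{-m+o(1)}$. The exponent does not depend on the dimension or on the size of the ball, and nothing is assumed about the geodesics or the topology. The same rate is attained by one long measurement with an explicit source, for all fractional orders. For Gel'fand's interior spectral problem, the upper bound replaces the known double logarithmic estimate and shows that $J$ eigenpairs determine the manifold up to $J^{-m/n+o(1)}$.

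\medskip\noindent
\textbf{Keywords}: inverse problem, heat equation, fractional diffusion, Gel'fand's problem, optimal stability
\end{abstract}

\section{Introduction}

\subsection{Statement of the problem and main results}

All manifolds below are smooth, connected, compact, without boundary, and of a fixed dimension $n\ge2$. Let $V_r=\{x\in\R^n:|x|<r\}$ and $V=V_1$. Fix an integer $m\ge4$ and a number $K\ge1$. We denote by $\cM=\cM(n,m,K)$ the class of Riemannian manifolds $(M,g)$ with a marked coordinate ball $V\subset M$ such that
\[
 \sum_{j=0}^{m-2}\|\nabla^j\mathrm{Ric}\|_\infty\le K,\qquad
 \operatorname{diam}M\le K,\qquad \operatorname{inj}M\ge K^{-1},
\]
and such that $K^{-1}I\le(g_{ij})\le KI$ and $|\partial g_{ij}|\le K$ on $V$. Thus $m$ counts the controlled derivatives of the metric. Any manifold, with a coordinate ball as small as we please, belongs to $\cM$ for large $K$. The metric on $V$ is not assumed to be known. Objects attached to a second manifold $(\wt M,\wt g)\in\cM$ carry a tilde, and $L^2(V)$ is taken with the Lebesgue measure.

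For $\alpha,\beta\in(0,1]$ and a source $f$ supported in $V$, let $u^f$ solve
\begin{equation}\label{eq:FDE}
 \partial_t^\alpha u+(-\Delta_g)^\beta u=f\quad\text{on }M\times(0,\infty),\qquad u|_{t=0}=0,
\end{equation}
where $\partial_t^\alpha$ is the Caputo derivative. The heat equation is the case $\alpha=\beta=1$. Put $L_Vf=u^f|_V$, and let $L_{V,T}$ be the bounded operator that $L_V$ induces on $L^2((0,T);L^2(V))$. Helin, Lassas, Ylinen and Zhang \cite{HLYZ} proved that $L_{V,T}$, and even its value on one source, determines $(M,g)$ up to an isometry.

We ask what remains of this when the data are inexact. The error in the manifold is measured by the Lipschitz distance $d_L(M,\wt M)$. This is the infimum of the numbers $\delta$ for which some diffeomorphism $\Phi:\wt M\to M$ satisfies $e^{-2\delta}\wt g\le\Phi^*g\le e^{2\delta}\wt g$.

\begin{theorem}\label{thm:main}
Let $T>0$ and $\alpha<2\beta$.
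\begin{enumerate}[(i)]
\item For every $\mu<m$ there is $\eps_0>0$ with the following property. If $0<\eps<\eps_0$ and $M,\wt M\in\cM$ satisfy
\begin{equation}\label{eq:data}
 \|L_{V,T}-\wt L_{V,T}\|\le\eps,
\end{equation}
then $M$ and $\wt M$ are diffeomorphic and $d_L(M,\wt M)\le|\log\eps|^{-\mu}$.
\item If $K\ge K_0(n,m)$, there is $c>0$ such that for every small $\eps$ some $M,\wt M\in\cM$ satisfy \eqref{eq:data} and $d_L(M,\wt M)\ge c|\log\eps|^{-m}$.
\end{enumerate}
Consequently, for $K\ge K_0$,
\[
 \sup\big\{d_L(M,\wt M): M,\wt M\in\cM\text{ satisfy \eqref{eq:data}}\big\}=|\log\eps|^{-m+o(1)}\qquad(\eps\to0).
\]
\end{theorem}

One measurement is enough for this rate if it lasts indefinitely. Take a sequence $(\psi_i)$ that is dense in the unit ball of $L^2(V)$, and define a bounded source, independent of the manifold and of the orders, by
\begin{equation}\label{eq:source}
 f_\star(t)=\sum_{i=1}^\infty\varpi(t-2^i)\psi_i,\qquad \varpi(t)=(1-t)e^{-t}1_{t>0}.
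\end{equation}

\begin{theorem}\label{thm:one}
For all $\alpha,\beta\in(0,1]$, Theorem~\ref{thm:main}(i) holds with \eqref{eq:data} replaced by
\[
 \sup_{t>0}\|L_Vf_\star(t)-\wt L_Vf_\star(t)\|_{L^2(V)}\le\eps .
\]
If $K\ge K_0$, no source in $L^\infty((0,\infty);L^2(V))$ gives such an estimate with $\mu>m$.
\end{theorem}

The proof also applies to spectral data. Write $A=-\Delta_g$. Let $0=\lambda_1<\lambda_2\le\cdots$ be its eigenvalues and $(\varphi_j)$ a corresponding real orthonormal basis.

\begin{theorem}\label{thm:spectral}
Let $0<\mu<m$, and let $J$ and $1/\eps$ be large enough, depending on $\mu$ and $\cM$. Suppose that $M,\wt M\in\cM$, that $|g-\wt g|\le\eps$ on $V$, and that
\[
 |\lambda_j-\wt\lambda_j|+\|\varphi_j-\wt\varphi_j\|_{L^2(V)}\le\eps\qquad(j\le J).
\]
Then $d_L(M,\wt M)\le J^{-\mu/n}+|\log\eps|^{-\mu}$.
\end{theorem}

\begin{remark}
Upper bounds for $d_L$ also bound the Gromov--Hausdorff distance, up to a constant factor. If all derivatives of the curvature are bounded a priori, the error decays faster than every power of $1/|\log\eps|$.
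\end{remark}

\begin{remark}
We do not settle the endpoint $\mu=m$, nor the case of finite $T$ when $\alpha\ge2\beta$. The number $\eps_0$ is not explicit.
\end{remark}

The upper bounds are proved in two stages, which are linked by the following notion. Let $\cH_\Lambda\subset L^2(M)$ be the span of the $\varphi_j$ with $\lambda_j\le\Lambda^2$.

\begin{definition}\label{def:transplant}
A \emph{$\Lambda$-transplantation} is a real linear operator $U:L^2(M)\to L^2(\wt M)$ with $\|U\|\le1$ such that
\begin{enumerate}[(a)]
\item $\|Uv-v\|_{L^2(V)}\le e^{-\Lambda}\|v\|$ for $v\in\cH_\Lambda$, and likewise for $U^*$ on $\wt\cH_\Lambda$;
\item $\|F(\wt A)U-UF(A)\|\le e^{-\Lambda}\Lip F$ for every Lipschitz function $F$ on $[0,\infty)$ that vanishes on $[\Lambda^2,\infty)$;
\item the metrics satisfy $|g-\wt g|\le e^{-\Lambda}$ on $V$.
\end{enumerate}
\end{definition}

The first stage builds $U$ from the operators $H(z)f=((z+A^\beta)^{-1}f)|_V$ on $L^2(V)$, which are Laplace transforms of the data. The second extracts a diffeomorphism from $U$.

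\begin{proposition}\label{prop:transplant}
There are $C_0$ and $\Lambda_0$ such that a $\Lambda$-transplantation exists whenever $\Lambda\ge\Lambda_0$ and $M,\wt M\in\cM$ satisfy
\begin{equation}\label{eq:resolvent}
 \|H(z)-\wt H(z)\|\le e^{-C_0\Lambda}\qquad(z\ge\Lambda^{2\beta}).
\end{equation}
\end{proposition}

\begin{theorem}\label{thm:rigidity}
For every $\mu<m$ there is $\Lambda_\mu$ such that $d_L(M,\wt M)\le\Lambda^{-\mu}$ whenever $M,\wt M\in\cM$ admit a $\Lambda$-transplantation with $\Lambda\ge\Lambda_\mu$.
\end{theorem}

\subsection{Motivation and literature}

Diffusion erases fine detail, so it is natural to ask which details of a medium can still be seen from a distance. Our results say that data of accuracy $\eps$ resolve the metric down to the length $1/|\log\eps|$, on the whole manifold and including regions where geodesics are trapped. Below this length only the a priori smoothness helps.

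Uniqueness for the geometric version of Gel'fand's problem comes from the boundary control method of Belishev and Kurylev \cite{BK} and from Tataru's unique continuation theorem \cite{T}. See \cite{HLOS} for measurements on open sets. The reduction of \eqref{eq:FDE} to this problem is due to \cite{HLYZ}, and Lassas and Wu \cite{LW} extended it to complete manifolds. Continuity of the inverse map, without a rate, was proved in \cite{AKKLT} and under weaker geometric bounds in \cite{HL}.

The closest earlier result is that of Bosi, Kurylev and Lassas \cite{BKL}. In our class with $m=5$, they bound the Gromov--Hausdorff distance by $C(\log|\log\eps|)^{-c}$ for interior spectral data, and they leave open whether two logarithms are needed. A similar bound holds for manifolds with boundary \cite{BILL}. Filippas and Oksanen \cite{FO1,FO2} relate such losses to the blow-up, near the light cone, of the constants in quantitative unique continuation \cite{LL1}. Baers and R\"uland \cite{BR} raise the question of one or two logarithms for the fractional anisotropic Calder\'on problem. H\"older estimates are known for wave data under assumptions on the geodesics \cite{SU}. In the other direction, Mandache \cite{M} and Koch, R\"uland and Salo \cite{KRS} showed that one logarithm cannot be avoided in related problems. For potentials in a Euclidean domain, Novikov \cite{N} obtained logarithmic exponents that grow with the smoothness, using complex geometrical optics.

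The exact exponent requires two things beyond a logarithmic estimate. First, $U$ must be localized down to the wavelength $1/\Lambda$ using only frequencies below $\Lambda$. We achieve this with an energy identity for a wave equation with an exponentially growing imaginary mass. Second, localization at a scale $h$ must be turned into an error $h^m$. We achieve this by a log-convexity argument for the moments of the kernel of $U$.

Several other ingredients are adapted from earlier work. Computing inner products of states from the data, and locating points by their distances to $V$, are ideas of the boundary control method. Proving unique continuation for waves by transforming to another equation goes back to Robbiano \cite{R}. Combining a spectral inequality with damping of high frequencies is the method of Lebeau and Robbiano \cite{LR}. Our examples use oscillation along a symmetry, as in \cite{M}. The word transplantation is taken from isospectral geometry \cite{B}.

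\subsection{Outline of the paper}

Section~\ref{sec:prelim} collects known facts. Section~\ref{sec:direct} contains the examples for the lower bounds and the energy estimate. In Section~\ref{sec:inverse} we prove Proposition~\ref{prop:transplant} and Theorem~\ref{thm:rigidity}, and then deduce Theorems~\ref{thm:main}--\ref{thm:spectral}. A lemma on distance functions is proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

The constants $c,C>0$ may change from line to line and are uniform over $\cM$. Geodesic balls are written $B(p,r)$, and functions on $V$ are extended by zero.

\subsection{The solution formula}

Put $e_\lambda(t)=t^{\alpha-1}E_{\alpha,\alpha}(-\lambda^\beta t^\alpha)$, where $E_{\alpha,\alpha}$ is the Mittag--Leffler function. By \cite[Section~3]{HLYZ}, the solution of \eqref{eq:FDE} with a smooth source compactly supported in $t>0$ is $u^f(t)=\int_0^te_A(t-t')f(t')\,dt'$. We use this formula to define $u^f$ for all locally square integrable $f$. The asymptotic expansion of $E_{\alpha,\alpha}$ \cite[Theorem~1.4]{P}, or $E_{1,1}=\exp$ if $\alpha=1$, gives
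\begin{equation}\label{eq:ML}
 |e_\lambda(t)|\le Ct^{\alpha-1}(1+|\lambda|^\beta t^\alpha)^{-2}\qquad(|\arg\lambda|\le\pi/4\text{ or }\lambda=0).
\end{equation}
The Laplace transform of $e_\lambda$ is $(s^\alpha+\lambda^\beta)^{-1}$. Hence, for bounded $f$,
\begin{equation}\label{eq:Laplace}
 \widehat{L_Vf}(s)=H(s^\alpha)\widehat f(s)\qquad(s>0).
\end{equation}

\subsection{Manifolds of bounded geometry}

We use the following facts about $M\in\cM$.
\begin{enumerate}[(G1)]
\item Every point is the centre of a harmonic chart of fixed size in which $g^{ij}(0)=\delta^{ij}$ and $\|g^{ij}\|_{C^\mu}\le C_\mu$ for all $\mu<m$. In such a chart $A=-g^{ij}\partial_i\partial_j$. The transition maps are bounded in $C^{\mu+1}$, and H\"older norms on $M$ refer to these charts. Every sequence in $\cM$ has a subsequence whose metrics, after diffeomorphisms, converge in $C^3$ on a fixed manifold. See \cite{A,HH} and \cite[Section~2.1]{BKL}.
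\item One has $cj^{2/n}\le\lambda_j\le Cj^{2/n}$ for $j\ge2$. For $\Lambda\ge2$ and $v\in\cH_\Lambda$,
\[
 \|\nabla^jv\|_\infty\le C\Lambda^{n/2+j}\|v\|\quad(j=0,1),\qquad \|v\|_{C^{\mu+1}}\le C_\mu\Lambda^C\|v\|.
\]
These follow from the heat kernel bounds of \cite{LY} and Schauder estimates.
\item For $\Lambda\ge2$ and $v\in\cH_\Lambda$ one has $\|v\|\le e^{C\Lambda}\|v\|_{L^2(V)}$ \cite{LR,JL}. The constant is uniform for uniformly Lipschitz and elliptic metrics on a fixed manifold \cite[Theorem~1.16]{LL2}, hence on $\cM$ by (G1). By duality, $v$ is the orthogonal projection onto $\cH_\Lambda$ of some $f\in L^2(V)$ with $\|f\|\le e^{C\Lambda}\|v\|$.
\end{enumerate}

Fix $0<r_0<1/(4K)$ so that $B(p,4r_0)\subset V_{3/4}$ for all $p\in V_{1/2}$ and $M\in\cM$. Part (ii) of the next lemma is a variant of a theorem of Ivanov \cite{I}.

\begin{lemma}\label{lem:distance}
There are $\delta_0,C>0$ such that the following hold for $M\in\cM$.
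\begin{enumerate}[(i)]
\item If $d(p,q)=r_0$, $d(p,x)\ge2r_0$ and $r_0+d(q,x)-d(p,x)\le2\delta_0$, then $d(q,\cdot)$ is smooth near $x$, and its first three covariant derivatives at $x$ are bounded by $C$.
\item $d(x,x')\le C\sup_{p\in V_{1/2}}|d(p,x)-d(p,x')|$ for all $x,x'\in M$.
\end{enumerate}
\end{lemma}

\section{Analysis of the direct problem}\label{sec:direct}

\subsection{Different metrics can have exponentially close data}

Let $\mathcal K(t)f=(e_A(t)f)|_V$ for $f\in L^2(V)$, so that $L_V$ is convolution with $\mathcal K$.

\begin{proposition}\label{prop:example}
Let $K\ge K_0(n,m)$. For every large integer $N$ there are $M_\pm\in\cM$ such that
\[
 d_L(M_+,M_-)\ge cN^{-m},\qquad \int_0^\infty\|\mathcal K_+(t)-\mathcal K_-(t)\|\,dt\le Ce^{-cN}.
\]
\end{proposition}

\begin{proof}
Take the torus $(\R/6\Z)\times(\R/2\pi\Z)^{n-1}$, with $V$ the unit ball at the origin. Choose a nonzero $b\in C_c^\infty(0,\frac12)$ with $b\ge0$. Put $b_\pm(x_1)=b(x_1-2)\pm b(x_1-3.5)$ and
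\[
 g_\pm=\big(1+N^{-m}b_\pm(x_1)\cos Nx_2\big)^2dx_1^2+dx_2^2+\dots+dx_n^2 .
\]
These metrics are bounded in $C^m$ and tend to the flat metric in $C^{m-1}$, so they belong to $\cM$ for large $K$. They are flat on $V$ and have the same volume.

We compare their shortest noncontractible loops. The loop $x_2=\pi/N$, $x_3=\dots=x_n=0$ has $g_+$-length $6-2N^{-m}\int b$. Let $B$ be a periodic primitive of $b_-$. The closed form $d(x_1+N^{-m}B(x_1)\cos Nx_2)$ has $g_-$-norm at most $1+CN^{2-2m}$. So a loop that winds in $x_1$ has $g_-$-length at least $6-CN^{2-2m}$. A loop that winds in another variable has length at least $2\pi>6$. Since $2m-2>m$, this gives the first inequality.

Let $\Gamma$ be the boundary of $\{|\arg\lambda|\le\pi/4,\ |\lambda|\ge c_1\}$, where $2c_1$ is a lower bound for the nonzero eigenvalues. On $\Gamma$ the resolvents $R_\pm=(A_\pm-\lambda)^{-1}$ have norm at most $C/|\lambda|$. Fix $\lambda\in\Gamma$ and $f\in L^2(V)$, and let $u=R_+f$.

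Let $\Sigma$ be the Fourier multiplier in $x_2$ that multiplies $e^{i(l+\nu N)x_2}$ by $(-1)^\nu$, where $l,\nu\in\Z$ and $-N/2<l\le N/2$. It commutes with derivatives and anticommutes with multiplication by $e^{\pm iNx_2}$. Hence $\Sigma A_+=A_-\Sigma$ for $2.5<x_1<5$. Also, $A_+=A_-$ outside $3.5\le x_1\le4$. Choose $\chi(x_1)$ supported in $[2.8,4.7]$ and equal to $1$ on $[3.2,4.3]$. With $w=\Sigma u-u$ we obtain
\begin{equation}\label{eq:glue}
 (A_--\lambda)(u+\chi w)=f-2\chi'\partial_1w-\chi''w .
\end{equation}

The function $w$ contains only $x_2$-frequencies of modulus at least $N/2$. On the flat slabs $2.5<x_1<3.5$ and $4<x_1<5$, its Fourier coefficient of frequency $\xi\in\Z^{n-1}$ solves $w_\xi''=(|\xi|^2-\lambda)w_\xi$. For $\lambda\in\Gamma$ and $|\xi|\ge N/2$, the root $\omega=(|\xi|^2-\lambda)^{1/2}$ satisfies $\operatorname{Re}\omega\ge c|\omega|$ and $|\omega|\ge cN$. Since $\chi'$ is supported well inside the slabs, the last two terms of \eqref{eq:glue} have norm at most $Ce^{-cN}\|u\|$. As $\chi=0$ on $V$, it follows that
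\[
 \|R_+f-R_-f\|_{L^2(V)}\le Ce^{-cN}|\lambda|^{-2}\|f\|.
\]

Now write $e_{A_\pm}(t)$ as a Cauchy integral over $\Gamma$ plus the contribution of the eigenvalue $0$. The latter contributions agree on $V$, because the volumes do. By \eqref{eq:ML}, $\int_0^\infty|e_\lambda(t)|\,dt\le C$ on $\Gamma$, and the second inequality follows.
\end{proof}

\subsection{Waves with a growing imaginary mass stay bounded in a light cone}

We consider the auxiliary equation
\begin{equation}\label{eq:KG}
 \partial_t^2w+Aw=\kappa^2e^{2\gamma t}w ,
\end{equation}
where $\gamma$ is fixed and $\kappa$ is large. Its solutions are typically exponentially large in $\kappa$. The next result excludes this inside the cone
\[
 \cC_r=\{(t,x):0<t<r-d(p,x)\}
\]
unless it already happens near the axis.

\begin{proposition}\label{prop:cone}
There are $\gamma,C>0$ with the following property. Let $M\in\cM$, $p\in M$, $0<r\le K$ and $\kappa\ge C$. For a smooth real solution $w$ of \eqref{eq:KG}, put
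\[
 \cD=\|w(0)\|_{H^1(M)}+\|\partial_tw(0)\|_{L^2(M)}+\|w\|_{H^1(\cC_r\cap\{d(p,x)<3r_0\})}.
\]
Then $\|w(t)\|_{L^2(B(p,\,r-t-1/\kappa))}\le\kappa^C\cD$ for all $t\ge0$.
\end{proposition}

\begin{proof}
\emph{Step 1: an identity.} Let $\rho$ be smooth on an open subset of $M$, with $|\nabla\rho|=1$ and $|\nabla^2\rho|+|\nabla^3\rho|\le C$. Put
\[
 f(s,x)=w(\rho(x)-s,x),\qquad Zf=\nabla\rho\cdot\nabla f+\tfrac12(\Delta\rho)f .
\]
In this step $t$ stands for $\rho(x)-s$, spatial derivatives are taken at fixed $s$, and $W=\kappa^2e^{2\gamma t}$. Equation \eqref{eq:KG} becomes
\[
 2\partial_sZf+\Delta f+Wf=0 .
\]
Multiply this by $-e^{-\gamma t}Zf$ and use
\begin{align*}
 fZf&=\tfrac12\dv(f^2\nabla\rho),\\
 \nabla f\cdot\nabla Zf&=\tfrac12\dv(|\nabla f|^2\nabla\rho)+\nabla^2\rho(\nabla f,\nabla f)+\tfrac12f\,\nabla\Delta\rho\cdot\nabla f .
\end{align*}
The result is
\begin{equation}\label{eq:identity}
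 -\partial_s\big(e^{-\gamma t}(Zf)^2\big)+\dv\Theta+e^{-\gamma t}Q=0,
\end{equation}
where
\begin{align*}
 \Theta&=e^{-\gamma t}\big(-Zf\,\nabla f+\tfrac12(|\nabla f|^2-Wf^2)\nabla\rho\big),\\
 Q&=\tfrac\gamma2(|\nabla f|^2+Wf^2)+\nabla^2\rho(\nabla f,\nabla f)
   +\tfrac12f\,\nabla\Delta\rho\cdot\nabla f+\tfrac\gamma2(\Delta\rho)fZf .
\end{align*}
Both terms in the first bracket of $Q$ have a positive sign because $e^{-\gamma t}$ decreases along $\nabla\rho$ while $e^{-\gamma t}W$ increases. Fix $\gamma\ge4\sup|\nabla^2\rho|+4$. Then $Q\ge Wf^2$ for large $\kappa$.

\emph{Step 2: the estimate near one geodesic.} For $r'\le r$ write $\mathcal N(r')=\|w\|_{H^1(\cC_{r'})}$, which is zero for $r'\le0$. Given $q$ with $d(p,q)=r_0$, put
\[
 \mathfrak e=r_0+d(q,\cdot)-d(p,\cdot)\ge0,\qquad
 \rho=r'-r_0-d(q,\cdot)=r'-d(p,\cdot)-\mathfrak e .
\]
Choose a uniformly Lipschitz function $0\le\chi\le1$ that is supported in $\{d(p,\cdot)\ge2r_0,\ \mathfrak e\le2\delta_0\}$ and equals $1$ on $\{d(p,\cdot)\ge3r_0,\ \mathfrak e\le\delta_0\}$. By Lemma~\ref{lem:distance}(i), Step~1 applies on the support of $\chi$, with a uniform $\gamma$.

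Multiply \eqref{eq:identity} by $\chi$ and integrate over $0<s<\rho(x)$. The boundary $s=0$ contributes $\int\chi e^{-\gamma t}(Zf)^2\ge0$ to the left side, and we discard this term. The boundary $s=\rho$ is the initial surface, and it contributes $O(\kappa^2\cD^2)$. Almost every point of the domain of integration with $\nabla\chi\ne0$ satisfies $d(p,x)<3r_0$ or $\mathfrak e\ge\delta_0$. In the second case $(t,x)\in\cC_{r'-\delta_0}$. Since $|\Theta|\le C(|\nabla f|^2+\kappa^2f^2)$, division by $\kappa^2$ gives
\begin{equation}\label{eq:tube}
 \iint_{0<t<\rho}\chi w^2\le C\big(\cD+\mathcal N(r'-\delta_0)\big)^2 .
\end{equation}

\emph{Step 3: induction on the radius.} Let $0<\delta<\delta_0$, and let $q$ run through a $\delta$-net of the sphere $\{d(p,\cdot)=r_0\}$ with at most $C\delta^{-n}$ points. If $d(p,x)\ge3r_0$, some $q$ is within $\delta$ of the point where a minimizing geodesic from $p$ to $x$ crosses the sphere. For this $q$ we have $\mathfrak e(x)\le\delta$. Summing \eqref{eq:tube} over $q$ therefore bounds $\|w\|_{L^2(\cC_{r'-\delta})}$.

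Apply the usual energy inequality on the domain of dependence $\cC_{r'-\delta}$, treating the right side of \eqref{eq:KG} as a source. This gives
\[
 \mathcal N(r'-\delta)+\sup_{t\ge0}\|w(t)\|_{L^2(B(p,\,r'-\delta-t))}
 \le C\kappa^2\delta^{-n}\big(\cD+\mathcal N(r'-\delta_0)\big).
\]
Using this at most $1+2K/\delta_0$ times with $\delta=\delta_0/2$ yields $\mathcal N(r-\delta_0)\le\kappa^C\cD$. One more application, with $r'=r$ and $\delta=1/\kappa$, proves the claim.
\end{proof}

From now on $\gamma$ is fixed. Let $Y(t,\lambda)$ solve
\[
 \partial_t^2Y=(\kappa^2e^{2\gamma t}-\lambda)Y,\qquad Y(0,\lambda)=1,\quad\partial_tY(0,\lambda)=0,
\]
so that $Y(t,A)v$ solves \eqref{eq:KG}.

\begin{lemma}\label{lem:Y}
Let $0\le t\le K$, $\lambda\ge0$ and $\kappa\ge1$.
\begin{enumerate}[(i)]
\item One has $Y(t,\lambda)=\int\cos(t'\sqrt\lambda)\,d\nu_t(t')$ for a positive measure $\nu_t$ on $[-t,t]$ of mass $Y(t,0)\in[\cosh\kappa t,e^{C\kappa}]$. In particular $Y(t,A)$ enlarges supports by at most $t$. Moreover, $Y$, $\partial_tY$ and their first derivatives in $\lambda$ are bounded by $e^{C\kappa}(1+\lambda)$.
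\item If $\lambda\ge2\kappa^2e^{2\gamma K}$, then $Y^2\le2$ and $(\partial_tY)^2\le\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\omega=\sqrt\lambda$, iterate the equation
\[
 Y(t)=\cos t\omega+\int_0^t\frac{\sin(t-t')\omega}{\omega}\,\kappa^2e^{2\gamma t'}Y(t')\,dt'
\]
and use $\omega^{-1}\sin t\omega=\frac12\int_{-t}^te^{it'\omega}dt'$. This gives $\nu_t$ as a sum of convolutions of positive even measures. The bounds on the mass follow by comparison with constant coefficients. The other assertions of (i) follow from the representation, from the equation for $Y$, and from finite speed of propagation. For (ii), note that $(\partial_tY)^2+(\lambda-\kappa^2e^{2\gamma t})Y^2$ decreases in $t$.
\end{proof}

\section{Analysis of the inverse problem}\label{sec:inverse}

\subsection{Close data produce a transplantation}

\begin{proof}[Proof of Proposition~\ref{prop:transplant}]
Put $\eta=e^{-C_0\Lambda}$. The constant $C_0$ is chosen last.

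\emph{Step 1: the metric on $V$.} Let $\sigma=\eta^{-1/3}$, $|x_0|<1-\sigma^{-1/2}$ and $|\xi|=1$. For a fixed nonzero $\chi\in C_c^\infty(V)$ put
\[
 v(x)=\chi(\sigma^{1/2}(x-x_0))e^{i\sigma\xi\cdot x},\qquad b=g^{ij}(x_0)\xi_i\xi_j .
\]
Then $\|(\sigma^{-2}A-b)v\|\le C\sigma^{-1/2}\|v\|$. The function $\phi(t)=(1+t^\beta)^{-1}$ satisfies $|\phi(t)-\phi(b)|\le C|t-b|$ for $t\ge0$. So for $z=\sigma^{2\beta}$ the spectral theorem gives
\[
 \|zH(z)v-\phi(b)v\|\le C\sigma^{-1/2}\|v\|.
\]
The same holds on $\wt M$. Hence $|\phi(b)-\phi(\wt b)|\le C\sigma^{-1/2}+\sigma^2\eta$. With the Lipschitz bounds on the metrics, we obtain
\begin{equation}\label{eq:metricV}
 |g-\wt g|\le C\eta^{1/6}\quad\text{on }V .
\end{equation}

\emph{Step 2: the operator $U$.} Let $\zeta=\Lambda^{2\beta}$ and $S(\lambda)=\zeta/(\zeta+\lambda^\beta)$. Write $S=S(A)$ and $\wt S=S(\wt A)$. The function $H-\wt H$ is holomorphic and uniformly bounded on the disc $|z-\zeta|\le3\zeta/4$, and its norm is at most $\eta$ on the radius $[\zeta,7\zeta/4]$. By the two constants theorem, its norm is at most $C\eta^\vartheta$ for $|z-\zeta|\le\zeta/2$, with an absolute $\vartheta\in(0,1/6]$. Cauchy's estimates give
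\begin{equation}\label{eq:powers}
 \|S^jf-\wt S^jf\|_{L^2(V)}\le C\zeta2^j\eta^\vartheta\|f\|\qquad(j\ge0,\ f\in L^2(V)).
\end{equation}

For an integer $q$, define $\mathcal J:L^2(V)^{q+2}\to L^2(M)$ by $\mathcal J(f_0,\dots,f_{q+1})=\sum_jS^jf_j$. The entries of $\mathcal J^*\mathcal J$ are the operators $f\mapsto(\det g)^{1/2}(S^{i+j}f)|_V$. By \eqref{eq:metricV} and \eqref{eq:powers},
\[
 \|\mathcal J^*\mathcal J-\wt{\mathcal J}^*\wt{\mathcal J}\|\le\delta^2:=C\zeta(q+2)4^q\eta^\vartheta .
\]
The square root is operator monotone, so $\||\mathcal J|-|\wt{\mathcal J}|\|\le\delta$. Take the polar decompositions $\mathcal J=\mathcal W|\mathcal J|$ and $\wt{\mathcal J}=\wt{\mathcal W}|\wt{\mathcal J}|$, and put $U=\wt{\mathcal W}\mathcal W^*$. Then $\|U\|\le1$ and $U\mathcal J-\wt{\mathcal J}=\wt{\mathcal W}(|\mathcal J|-|\wt{\mathcal J}|)$, with a symmetric formula for $U^*$. Thus
\begin{equation}\label{eq:USj}
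 \|US^jf-\wt S^jf\|\le\delta\|f\|,\quad\|U^*\wt S^jf-S^jf\|\le\delta\|f\|\qquad(0\le j\le q+1).
\end{equation}
The case $j=0$, duality and \eqref{eq:metricV} give $\|Uv-v\|_{L^2(V)}\le C\delta\|v\|$ for all $v\in L^2(M)$, and likewise for $U^*$.

\emph{Step 3: intertwining.} Let $\varphi$ be a normalized eigenfunction with eigenvalue $\lambda\le\Lambda^2$, so that $S(\lambda)\ge1/2$. Put $\Lambda'=3^{1/(2\beta)}\Lambda$. By (G3), $\varphi$ is the projection onto $\cH_{\Lambda'}$ of some $f\in L^2(V)$ with $\|f\|\le e^{C'\Lambda}$. Since $\|S\|\le1/4$ on $\cH_{\Lambda'}^\perp$,
\[
 \|S(\lambda)^{-q}S^qf-\varphi\|\le C2^{-q}e^{C'\Lambda}.
\]
By \eqref{eq:USj}, $\|(\wt SU-US)S^qf\|\le2\delta\|f\|$. Therefore
\begin{equation}\label{eq:quasi}
 \|(\wt S-S(\lambda))U\varphi\|\le C(2^{-q}+2^q\delta)e^{C'\Lambda}.
\end{equation}
Choose $q=\lceil2(C'+3)\Lambda\rceil$ and then $C_0$ large. For large $\Lambda$, properties (a) and (c) hold, and the right side of \eqref{eq:quasi} is at most $e^{-2\Lambda}$.

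Let $F$ be as in (b). The function $S$ is decreasing and $|S'|\ge\beta/(4\Lambda^2)$ on $(0,\Lambda^2]$. So $|F(\lambda')-F(\lambda)|\le C\Lambda^2\Lip F\,|S(\lambda')-S(\lambda)|$ for all $\lambda'\ge0$. By \eqref{eq:quasi}, the operator $\mathcal X=F(\wt A)U-UF(A)$ satisfies $\|\mathcal X\varphi\|\le C\Lambda^2e^{-2\Lambda}\Lip F$. The same argument applies to $\mathcal X^*$.

Let $\Pi$ and $\wt\Pi$ project onto $\cH_\Lambda$ and $\wt\cH_\Lambda$. Their ranks are at most $C\Lambda^n$, and $(1-\wt\Pi)\mathcal X(1-\Pi)=0$. Hence
\[
 \|\mathcal X\|\le\|\mathcal X\Pi\|+\|\mathcal X^*\wt\Pi\|\le C\Lambda^{2+n/2}e^{-2\Lambda}\Lip F,
\]
which proves (b).
\end{proof}

\subsection{A transplantation is local at the scale of the wavelength}\label{sec:local}

Until the end of the proof of Theorem~\ref{thm:rigidity}, we consider a sequence of pairs $M,\wt M\in\cM$ with $\Lambda$-transplantations $U$, where $\Lambda\to\infty$. The index of the sequence is suppressed, and finitely many terms may be discarded. A quantity is \emph{negligible} if it is $O(\Lambda^{-j})$ for every $j$. We write $a\la b$ if $a\le C_\eta\Lambda^\eta b$ for every $\eta>0$. All such bounds are uniform in the points involved. Put
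\[
 \tau=\Lambda^{-1}\log^2\Lambda,\qquad\ell=\lceil\log\Lambda\rceil,\qquad h=2(\ell+1)\tau .
\]
Then $\Lambda^{-1}\le h\la\Lambda^{-1}$.

\begin{proposition}\label{prop:local}
There are operators $P:L^2(M)\to\wt\cH_\Lambda$ with $\|P\|\le1$, maps $\Psi:\wt M\to M$, not necessarily continuous, and a constant $C_1$ with the following properties.
\begin{enumerate}[(i)]
\item $|d(p,\Psi y)-\wt d(p,y)|\le2h$ for $p\in V_{1/2}$ and $y\in\wt M$. The image of $\Psi$ is $C_1h$-dense, and
\[
 c\,\wt d(y,y')-Ch\le d(\Psi y,\Psi y')\le C\wt d(y,y')+Ch .
\]
\item The functions $P1-1$ and $\wt APv-PAv$, for smooth $v$ with $\|v\|_{L^2}\le1$, are negligible in $L^\infty$.
\item For $|v|\le1$ and $j=0,1$, up to a negligible error,
\[
 |\nabla^jPv(y)|\la h^{-j}\sup_{B(\Psi y,C_1h)}|v| .
\]
\item If $y\in V_{1/2}$, $|v|\le1$, and $A^jv=0$ on $B(y,2h)$ for a fixed $j$, then $Pv-v$ is negligible in $L^2(B(y,h))$.
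\end{enumerate}
\end{proposition}

\begin{proof}
Take $\kappa=c_0\Lambda$ with $c_0$ so small that $2\kappa^2e^{2\gamma K}\le\Lambda^2/2$ and that $e^{C\kappa}\le e^{\Lambda/8}$ in Lemma~\ref{lem:Y}. Let $\theta$ equal $1$ on $[0,\Lambda^2/2]$, vanish on $[\Lambda^2,\infty)$, and be affine in between. Define
\[
 G(\lambda)=\frac{Y(\tau,\lambda)}{Y(\tau,0)},\qquad F=1-(1-G^2)^\ell,\qquad P=(F\theta)(\wt A)\,U\,\theta(A).
\]
The number $1/Y(\tau,0)\le1/\cosh(c_0\log^2\Lambda)$ is negligible. By Lemma~\ref{lem:Y}, $|G|\le1$, $\Lip G\le\tau^2/2$, and $G$ is negligible on $[\Lambda^2/2,\infty)$. So $0\le F\le1$, $F(0)=1$, $\Lip F\le1$, and $F(1-\theta)$ is negligible. By (b),
\begin{equation}\label{eq:same}
 P,\quad(F\theta)(\wt A)U,\quad U(F\theta)(A)\quad\text{differ by negligible operators on }L^2 .
\end{equation}

\emph{Step 1: vanishing on balls is preserved.} Let $p\in V_{1/2}$ and $r\le K$, and let $v\in H^1(M)$ vanish on $B(p,r)$ and have norm one. We claim that
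\begin{equation}\label{eq:balls}
 \|Pv\|_{L^2(\wt B(p,r-h))}\quad\text{is negligible.}
\end{equation}
We may assume $r>h$. Put
\[
 w(t)=Y(t,A)\theta(A)v,\qquad\wt w(t)=Y(t,\wt A)\theta(\wt A)Uv .
\]
Since $Y(t,A)v$ vanishes on $\cC_r$, we have $w=-Y(t,A)(1-\theta)(A)v$ there. Lemma~\ref{lem:Y}(ii) gives $\|w\|_{H^1(\cC_r)}\le C$.

By (a) and (b), the functions $\wt w-w$ and $\partial_t(\wt w-w)$ have norm at most $\Lambda^Ce^{-7\Lambda/8}$ in $L^2(V)$ for $t\le K$. Both $w$ and $\wt w$ have norm at most $\Lambda^Ce^{\Lambda/8}$ in $H^2(V_{3/4})$. By interpolation, $\wt w-w$ is negligible in $H^1((0,K)\times V_{3/4})$. By (c), the part of $\wt\cC_{r-1/\kappa}$ where $\wt d(p,x)<3r_0$ lies in $\cC_r$.

We may thus apply Proposition~\ref{prop:cone} to $\wt w$, with radius $r-1/\kappa$ and with $\cD\le C\Lambda$. It gives $\|\wt w(\tau)\|_{L^2(\wt B(p,r-2\tau))}\le\Lambda^C$. Dividing by $Y(\tau,0)$, we see that $(G\theta)(\wt A)Uv$ is negligible in $L^2(\wt B(p,r-2\tau))$.

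Finally, $F=F_1G$ with $F_1=G\sum_{j<\ell}(1-G^2)^j$. The operator $F_1(\wt A)$ has norm at most $\ell$ and enlarges supports by at most $2\ell\tau$. Together with \eqref{eq:same}, this proves \eqref{eq:balls}. By \eqref{eq:same} and symmetry, the corresponding statement holds for $P^*$.

\emph{Step 2: the kernel.} By (G2), the kernel $P(y,x)$ has Lipschitz constant at most $\Lambda^C$. Test \eqref{eq:balls} and its counterpart against bumps of width $\Lambda^{-j}$ in both variables, for arbitrary $j$. It follows that $P(y,x)$ is negligible unless
\begin{equation}\label{eq:related}
 \sup_{p\in V_{1/2}}|d(p,x)-\wt d(p,y)|\le2h .
\end{equation}

Apply (b) to a function that equals $1$ at $0$ and vanishes at all nonzero eigenvalues. This shows that $U1$ is a constant up to a negligible error, and by (a) the constant is $1$ up to a negligible error. By (b) again, both $\wt AP$ and $PA$ differ negligibly from $\wt A(F\theta^2)(\wt A)U$. Now (ii) follows from (G2).

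Since $P1-1$ is negligible, every $y$ satisfies \eqref{eq:related} with some $x$. Call one such point $\Psi y$. By symmetry every $x$ satisfies \eqref{eq:related} with some $y$. Lemma~\ref{lem:distance}(ii), on both manifolds, gives (i). It also shows that $P(y,x)$ is negligible for $x\notin B(\Psi y,C_1h)$. By (G2), $\|\nabla_y^jP(y,\cdot)\|_{L^2}\le C\Lambda^{n/2+j}$, and (iii) follows from the Cauchy--Schwarz inequality.

\emph{Step 3: polyharmonic functions.} If $A^jv=0$ on $B(y,r)$, then by finite speed of propagation
\[
 \cos(t\sqrt A)v=\sum_{i<j}\frac{(-t^2A)^iv}{(2i)!}\quad\text{on }B(y,r-|t|).
\]
The function $G^2$ is an average of the functions $\cos(t\sqrt\lambda)$ with $|t|\le2\tau$. So $(1-G^2)(A)v$ is annihilated by $A^{j-1}$ on $B(y,r-2\tau)$. In the situation of (iv), iteration gives $F(A)v=v$ on $B(y,h)$ as soon as $\ell\ge j$. By \eqref{eq:same} and (a), $Pv-F(A)v$ is negligible in $L^2(V)$. This proves (iv).
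\end{proof}

\subsection{A local transplantation determines the metric}\label{sec:moments}

Proposition~\ref{prop:local} locates points only up to $h$. We now show that the metrics agree up to $h^m$. Throughout, $\mu$ denotes an arbitrary number in $(m-1,m)$.

Fix a small $r_1>0$, and write $B_a=\{x\in\R^n:|x|<ar_1\}$. Let $X:O\to B_8$ be a harmonic chart of $M$ as in (G1). We take $r_1$ so small that $X$ changes distances by a factor at most $1.1$. Let $\chi\in C_c^\infty(B_8)$ equal $1$ on $B_7$. For a function $v$ on $B_8$ we abbreviate $P((\chi v)\circ X)$ to $Pv$. We transplant the coordinates by putting
\[
 \wt X=(Px^1,\dots,Px^n).
\]

\begin{lemma}\label{lem:chart}
There is an open set $\wt O\subset\wt M$, containing $\Psi^{-1}X^{-1}(B_3)$, that $\wt X$ maps diffeomorphically onto $B_4$. This map and its inverse are bounded in $C^{\mu+1}$. On $\wt O$ one has $|\wt X-X\circ\Psi|\la h$, and $\wt A\wt X$ is negligible.
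\end{lemma}

\begin{proof}
Put $\Omega_a=\Psi^{-1}X^{-1}(B_a)$. Apply Proposition~\ref{prop:local}(ii),(iii) to $x^i-X^i(\Psi y)$ and to $A(\chi x^i)$, which vanishes on $B_7$. We find that on $\Omega_6$ one has $|\wt X-X\circ\Psi|\la h$ and $\wt A\wt X$ is negligible.

By Proposition~\ref{prop:local}(i), $\Omega_6$ contains a neighbourhood of $\Omega_5$ of fixed width. On a smaller neighbourhood of fixed width, $\wt A\wt X$ is negligible in $C^{\mu-1}$, by interpolation with (G2). Schauder estimates then bound $\wt X$ in $C^{\mu+1}$ on such a neighbourhood.

Moreover, $|\wt X(y)-\wt X(y')|\ge c\,\wt d(y,y')-h^{3/4}$ on $\Omega_6$. Taking $\wt d(y,y')=h^{1/2}$ and using the $C^2$ bound, we see that $(d\wt X)^{-1}$ is bounded on $\Omega_5$. So $\wt X$ is injective on balls of a fixed radius centred in $\Omega_5$. The same inequality then makes it injective on $\Omega_5$.

Let $\wt O=\Omega_5\cap\wt X^{-1}(B_4)$. It contains $\Omega_3$, which is not empty, and its $h$-neighbourhood lies in $\Omega_5$. Hence $\wt O$ is open and $\wt X:\wt O\to B_4$ is a proper local diffeomorphism. It is therefore onto.
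\end{proof}

We use $x=X$ and $y=\wt X$ as coordinates. Then $g^{ij}$ and $\wt g^{ij}$ are both functions on $B_4$, bounded in $C^\mu$. Put $\Delta_0=\wt g^{ij}(y)\partial_{y^i}\partial_{y^j}$. By Lemma~\ref{lem:chart} and Proposition~\ref{prop:local}, every fixed polynomial $v$ satisfies
\begin{equation}\label{eq:intertwine}
 \Delta_0Pv=P(g^{ij}\partial_i\partial_jv)\quad\text{on }B_4
\end{equation}
up to a negligible error. Define the \emph{moments} of $P$ in the chart $X$ by
\[
 a_k(y,\xi)=\frac1{k!}P\big[(\xi\cdot(x-y))^k\big](y),
\]
where $P$ acts in $x$. These are homogeneous polynomials of degree $k$ in $\xi\in\R^n$. We measure them by their coefficients, and $\partial$ denotes derivatives in $y$. By Proposition~\ref{prop:local}(iii),
\begin{equation}\label{eq:apriori}
 |a_k|\la h^k,\qquad|\partial a_k|\la h^{k-1}.
\end{equation}
By (G2), each $a_k$ is bounded in $C^3$ by a power of $\Lambda$. By the choice of $\wt X$, both $a_0-1$ and $a_1=(\xi\cdot y)(1-a_0)$ are negligible, and by interpolation they are negligible in $C^2$.

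As formal power series in $\xi$, we have $P[e^{\xi\cdot x}]=e^{\xi\cdot y}\sum_ka_k$. For $k\ge1$, the terms of degree $k+1$ in \eqref{eq:intertwine} give, up to a negligible error,
\[
 \Delta_0a_{k+1}+2\wt g^{ij}\xi_i\partial_{y^j}a_k+\wt g^{ij}\xi_i\xi_ja_{k-1}
 =\frac{P\big[g^{ij}(x)\xi_i\xi_j(\xi\cdot(x-y))^{k-1}\big](y)}{(k-1)!}.
\]
Expand $g^{ij}(x)$ around $y$ to order $m-1$, with remainder $O(|x-y|^\mu)$. Since
\[
 \frac1{(k-1)!}P\big[(x-y)^\nu(\xi\cdot(x-y))^{k-1}\big](y)=\partial_\xi^\nu a_{k-1+|\nu|},
\]
we arrive at the system
\begin{equation}\label{eq:system}
 \Delta_0a_{k+1}+Da_k=b\,a_{k-1}+R_k,\qquad|R_k|\la h^{m+k-1}+\sum_{l=k+1}^{k+m-2}|a_l|,
\end{equation}
for $k\ge1$. Here all coefficients are evaluated at $y$, and
\[
 b=(g^{ij}-\wt g^{ij})\xi_i\xi_j,\qquad
 D=2\wt g^{ij}\xi_i\partial_{y^j}-(\partial_lg^{ij})\xi_i\xi_j\partial_{\xi_l}.
\]
When $g=\wt g$, the equation $Da=0$ is the equation of Killing tensors.

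\begin{lemma}\label{lem:moments}
Suppose that $|a_k|\la h^{m+k-1}$ on $B_1$ for every $k\ge2$. Then the same holds on $B_3$, and $|g^{ij}-\wt g^{ij}|\la h^m$ on $B_3$.
\end{lemma}

\begin{proof}
For a sequence $f$ of functions on $B_4$, let $[f]$ be the supremum of the numbers $a$ such that $f=O(h^a)$ uniformly on every compact subset. Put $[f]_1=\min\{[f],[\partial f]\}$. If $f$ is bounded in $C^1$ by a power of $\Lambda$, then $[f]\ge a$ as soon as $f=O(h^a)$ in $L^p_{\rm loc}$ for all $p<\infty$, by the Gagliardo--Nirenberg inequality. So interior $L^p$ estimates can be used to bound these exponents. In particular,
\begin{equation}\label{eq:elliptic}
 [\partial^2a_k]\ge\min\{[\Delta_0a_k],[a_k]\}.
\end{equation}

For $t>0$, let $f^{(t)}$ be the mollification of $f$ at the scale $h^t$, with a compactly supported kernel whose moments of orders $1,\dots,m$ vanish. Integration by parts and Taylor's formula give
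\begin{equation}\label{eq:mollify}
 [(\Delta_0f)^{(t)}]\ge\max\{[f]_1-t,\,[f]-2t\},\quad
 [f-f^{(t)}]\ge[\partial f]+t,\quad[b-b^{(t)}]\ge mt .
\end{equation}

\emph{Step 1: a first bound for $b$.} For $k=1$, the system says that $b=\Delta_0a_2-R_1$ up to a negligible error. Hence
\begin{equation}\label{eq:bottom}
 [b]\ge\min\{mt,\ [(\Delta_0a_2)^{(t)}],\ [R_1]\}\qquad(t>0).
\end{equation}
With $t=1/3$ and \eqref{eq:apriori} this gives $[b]\ge4/3$, because $m\ge4$.

\emph{Step 2: an inequality of Korn type.} Let $f(y,\xi)$ be a homogeneous polynomial of a fixed degree in $\xi$. For $1<a<a'<4$ and $1<p<\infty$ we claim that
\begin{equation}\label{eq:Korn}
 \|f\|_{W^{1,p}(B_a)}\le C\big(\|Df\|_{L^\infty(B_{a'})}+\|f\|_{L^\infty(B_{1/2})}\big),
\end{equation}
where $C$ may depend on $a,a',p$ and the degree.

Regard $D$ as a vector field in $(y,\xi)$. Start an integral curve at $y_0\in B_{a'}\setminus B_{1/2}$, with a unit vector $\xi$ within the angle $1/20$ of $-y_0$. By Step~1, $\wt g^{ij}=\delta^{ij}+O(r_1)$, and $\xi$ changes by $O(r_1)$ in a time $O(r_1)$. If $r_1$ is small, $\dot y$ thus stays within the angle $1/10$ of $-y_0$, and the curve reaches $B_{1/2}$ without leaving $B_{a'}$. Integration along it bounds $f(y_0,\xi)$ by the right side of \eqref{eq:Korn} for $\xi$ in a spherical cap of fixed size. This bounds all coefficients of $f(y_0,\cdot)$.

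Next regard $D$ as a system in $y$. Its principal symbol at a covector $\omega\ne0$ is multiplication by the nonzero polynomial $2i\,\wt g^{jl}\xi_j\omega_l$, which is injective. So $D$ is overdetermined elliptic, and the interior $L^p$ estimate gives \eqref{eq:Korn}.

\emph{Step 3: the exponents.} Put
\[
 \sigma_1=[b],\qquad\sigma_k=[a_k]_1-(k-1)\quad(k\ge2),\qquad\sigma=\inf_{k\ge1}\sigma_k .
\]
By \eqref{eq:apriori}, $\sigma\ge0$. It suffices to prove that $\sigma\ge m$. Suppose that $\sigma<m$. Choose $0<\delta\le1/3$ with $\sigma+\delta\le m(1-\delta)$, and put $\bar\sigma_k=\min\{\sigma_k,\sigma+\delta\}$.

The lower order terms of \eqref{eq:system} satisfy
\begin{equation}\label{eq:lower}
 [R_k]\ge k-1+\sigma+\delta\quad(k\ge1),\qquad[b\,a_{k-1}]\ge k-1+\sigma+\delta\quad(k\ge2).
\end{equation}
The first bound holds because $[a_l]\ge\sigma+k$ for $l\ge k+1$. The second holds because $[b]\ge4/3$ and $[a_{k-1}]\ge\sigma+k-2$.

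Now use \eqref{eq:bottom} with $t=1-\delta$. Since $[a_2]_1-t\ge\sigma+\delta$, we obtain
\begin{equation}\label{eq:first}
 \bar\sigma_1=\sigma+\delta .
\end{equation}

\emph{Step 4: concavity.} Let $k\ge2$. Equation \eqref{eq:system} with index $k-1$, together with \eqref{eq:elliptic} and \eqref{eq:lower}, gives $[\partial^2a_k]\ge k-2+\bar\sigma_{k-1}$. The same lower bound holds for $[\partial a_k]$. By \eqref{eq:mollify},
\begin{equation}\label{eq:high}
 [a_k-a_k^{(t)}]_1\ge k-1+(\bar\sigma_{k-1}-1+t).
\end{equation}

Next mollify \eqref{eq:system} with index $k$, for some $t\ge\delta$. The coefficients of $D$ are uniformly Lipschitz, so
\[
 [Da_k^{(t)}-(Da_k)^{(t)}]\ge[a_k]_1+t\ge k-1+\sigma+\delta .
\]
Also $[(\Delta_0a_{k+1})^{(t)}]\ge k+\bar\sigma_{k+1}-t$. By hypothesis, $|a_k^{(t)}|\la h^{m+k-1}$ on $B_{1/2}$. So \eqref{eq:lower} and \eqref{eq:Korn} give
\begin{equation}\label{eq:low}
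 [a_k^{(t)}]_1\ge k-1+\min\{\bar\sigma_{k+1}+1-t,\ \sigma+\delta\}.
\end{equation}

Take $t=1+(\bar\sigma_{k+1}-\bar\sigma_{k-1})/2$, which is at least $5/6$. Then \eqref{eq:high} and \eqref{eq:low} yield
\[
 \bar\sigma_k\ge\tfrac12(\bar\sigma_{k-1}+\bar\sigma_{k+1})\qquad(k\ge2).
\]
An infinite concave sequence that is bounded below is nondecreasing. By \eqref{eq:first}, $\sigma_k\ge\sigma+\delta$ for all $k$. This contradicts the definition of $\sigma$.
\end{proof}

To pass from chart to chart we need an invariant form of the moment bounds. Let $\Omega\subset\wt M$. A map $\Phi:\Omega\to M$ (more precisely, a sequence of such maps) is called \emph{good} if $d(\Phi y,\Psi y)\la h$ and if, for every $k\ge1$,
\begin{equation}\label{eq:good}
 |P(v_1\cdots v_k)(y)|\la h^{m+\max\{k,2\}-1}\qquad(y\in\Omega),
\end{equation}
uniformly for functions $v_i$ that vanish at $\Phi y$ and obey fixed bounds in $C^{\mu+1}(M)$ for all $\mu<m$.

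In a harmonic chart, Taylor's formula to order $m$ writes such a product as a polynomial vanishing to order $k$ at $\Phi y$, plus $O(d(\cdot,\Phi y)^{\mu+k})$. By Proposition~\ref{prop:local}(iii), the remainder contributes $\la h^{m+k}$. It is therefore enough to check the bound \eqref{eq:good} for polynomials that vanish to order $k$ at $\Phi y$.

\begin{lemma}\label{lem:good}
\begin{enumerate}[(i)]
\item The identity map on $V_{1/4}$ is good.
\item If $|a_k|\la h^{m+k-1}$ on $B_3$ for all $k\ge2$, then $X^{-1}\circ\wt X$ is good on $\wt O\cap\wt X^{-1}(B_3)$.
\item If $\Phi$ is good on $\Omega$, then in any chart $X$ as above, $|\wt X-X\circ\Phi|\la h^{m+1}$ and $|a_k|\la h^{m+k-1}$ on $\Omega\cap\wt O$, for all $k\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Taking $p=y$ in Proposition~\ref{prop:local}(i) gives $d(y,\Psi y)\le2h$ on $V_{1/2}$. Fix $y\in V_{1/4}$ and a harmonic chart centred at $y$, and let $\mathcal B=B(y,(C_1+3)h)$. Let $q$ be a polynomial of bounded degree and with bounded coefficients that vanishes to order $k\ge0$ at $y$. We claim that for each $j\ge0$ there is $v\in C^\infty(\overline{\mathcal B})$ with
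\[
 A^jv=0,\qquad|v-q|\la h^{m+k}+h^{2j}\quad\text{on }\mathcal B .
\]
For $j=0$ take $v=0$. For $j\ge1$ put $k'=\max\{k-2,0\}$. Replacing $g^{ij}$ by its Taylor polynomial, we find a polynomial $q'$ vanishing to order $k'$ with $|Aq-q'|\la h^{m+k'}$ on $\mathcal B$. Let $v'$ be given by the claim for $q'$ and $j-1$. Solve $Av=v'$ in $\mathcal B$ with $v=q$ on $\partial\mathcal B$. The maximum principle gives $|v-q|\le Ch^2\sup|v'-Aq|$, which proves the claim.

Now let $k\ge1$ and $2j\ge m+k$, and extend $v$ by zero. On $B(y,h)$ write
\[
 Pq-q=(Pv-v)+P(q-v)-(q-v).
\]
By Proposition~\ref{prop:local}(iii),(iv), the first term is negligible in $L^2$ and the others are $\la h^{m+k}$. Also $|\nabla(Pq-q)|\la h^{-1}$. Averaging over $B(y,h^{m+k+1})$ gives $|Pq(y)|\la h^{m+k}$, as required.

(ii) For a polynomial $q$ vanishing to order $k$ at $y$, the number $Pq(y)$ is a combination of coefficients of the $a_l(y)$ with $l\ge k$. Since $a_1$ is negligible, \eqref{eq:good} follows.

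(iii) Put $v_i=(\chi x^i)\circ X-X^i(\Phi y)$. The case $k=1$ of \eqref{eq:good} gives the first bound. So near $\Phi y$ we have $x^i-\wt X^i(y)=v_i+c_i$, with constants $|c_i|\la h^{m+1}$. Expand a product of $k\ge2$ such factors and apply $P$. The term without constants is $\la h^{m+k-1}$ by \eqref{eq:good}. The others are $\la h^{m+1}h^{k-1}$ by Proposition~\ref{prop:local}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
If the theorem fails for some $\mu_0<m$, there is a sequence as in Section~\ref{sec:local} with $d_L(M,\wt M)>\Lambda^{-\mu_0}$. We obtain a contradiction by showing that $d_L(M,\wt M)\la h^m$ along a subsequence.

Choose a maximal $r_1/4$-separated set $x_1,\dots,x_I\in M$, with $x_1$ the centre of $V$. Order it so that each later point is within $r_1$ of an earlier one. After passing to a subsequence, $I$ and the choice of these earlier points are constant. Let $X_i$ be a harmonic chart centred at $x_i$. Let $\wt X_i:\wt O_i\to B_4$ be the chart of Lemma~\ref{lem:chart}, and put $\Phi_i=X_i^{-1}\circ\wt X_i$. The sets $\wt X_i^{-1}(B_{1/2})$ cover $\wt M$.

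If $r_1$ is small, Proposition~\ref{prop:local}(i) gives $\wt X_1^{-1}(B_1)\subset V_{1/4}$. For $i>1$ we have $\wt X_i^{-1}(B_1)\subset\wt X_j^{-1}(B_3)$ for some $j<i$. Induction on $i$, using Lemmas~\ref{lem:moments} and~\ref{lem:good}, shows that $\Phi_i$ is good on $\wt X_i^{-1}(B_3)$ and that
\[
 |\Phi_i^*g-\wt g|\la h^m\quad\text{on }\wt X_i^{-1}(B_3).
\]
By Lemma~\ref{lem:good}(iii), $d(\Phi_iy,\Phi_jy)\la h^{m+1}$ on the overlaps of these sets. The maps $\Phi_i$ are bounded in $C^{\mu+1}$ for all $\mu<m$. By interpolation, the $C^1$ distance between $\Phi_i$ and $\Phi_j$ is $\la h^m$ on $\wt X_i^{-1}(B_1)\cap\wt X_j^{-1}(B_1)$.

By (G1) we may assume that $M$ is a fixed submanifold of a Euclidean space and that the metrics $g$ converge on it. Let $\pi$ be the nearest point projection onto $M$. Let $(\chi_i)$ be a partition of unity on $\wt M$ with bounded gradients, subordinate to the sets $\wt X_i^{-1}(B_1)$. Put
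\[
 \Phi=\pi\Big(\sum_i\chi_i\Phi_i\Big).
\]
On $\wt X_i^{-1}(B_1)$, the $C^1$ distance between $\Phi$ and $\Phi_i$ is $\la h^m$. Hence $|\Phi^*g-\wt g|\la h^m$. In particular $\Phi$ is a local diffeomorphism, and so it is onto.

Being $C^1$-close to the $\Phi_i$, the map $\Phi$ is injective on balls of a fixed radius. Since $d(\Phi y,\Psi y)\la h$, Proposition~\ref{prop:local}(i) shows that $\Phi y=\Phi y'$ implies $\wt d(y,y')\la h$. Thus $\Phi$ is a diffeomorphism, and $d_L(M,\wt M)\la h^m$.
\end{proof}

In the remaining proofs, constant factors are absorbed by applying Theorem~\ref{thm:rigidity} with an exponent between $\mu$ and $m$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s\ge1$ and $\|\psi\|_{L^2(V)}=1$, and put $u=(L_V-\wt L_V)(e^{-st}\psi)$. By \eqref{eq:data} and the Cauchy--Schwarz inequality, $\|\int_0^Te^{-st}u\,dt\|\le\eps/(2s)$. By \eqref{eq:ML}, $\|u(t)\|\le Ct^\alpha$ for all $t$. So \eqref{eq:Laplace} gives
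\[
 \|H(s^\alpha)-\wt H(s^\alpha)\|\le\eps+Ce^{-sT}.
\]
If $s^\alpha\ge\Lambda^{2\beta}$, then $s\ge\Lambda^{2\beta/\alpha}$, where $2\beta/\alpha>1$. Hence \eqref{eq:resolvent} holds with $\Lambda=|\log\eps|/(2C_0)$ for small $\eps$. Part (i) follows from Proposition~\ref{prop:transplant} and Theorem~\ref{thm:rigidity}.

Part (ii) follows from Young's inequality and Proposition~\ref{prop:example}, with $N=\lceil C|\log\eps|\rceil$ for a large $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
For $\|\psi\|\le1$ we have $\|L_V(\varpi\psi)(t)\|\le C/(1+t)$. For the nonzero eigenvalues this follows from \eqref{eq:ML}. For the eigenvalue $0$, split the convolution of $t^{\alpha-1}$ with $\varpi=(te^{-t})'$ at $t/2$, and integrate by parts on the first half.

Fix $t>0$ and $\psi$, and choose a subsequence with $\psi_i\to\psi$. For large $i$, the pulses in \eqref{eq:source} with index greater than $i$ have not started at the time $2^i+t$. Those with index less than $i$ contribute $O(i2^{-i})$. Thus $L_Vf_\star(2^i+t)\to L_V(\varpi\psi)(t)$, and the same holds on $\wt M$. It follows that $\|(L_V-\wt L_V)(\varpi\psi)(t)\|\le\eps$ for all $t$.

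Since $\widehat\varpi(s)=s/(1+s)^2$, formula \eqref{eq:Laplace} gives $\|H(z)-\wt H(z)\|\le4\eps$ for all $z\ge1$. Proposition~\ref{prop:transplant} and Theorem~\ref{thm:rigidity} now apply with $\Lambda=|\log\eps|/(2C_0)$.

Finally, the manifolds of Proposition~\ref{prop:example} respond to any bounded source $f$ with a difference of at most $Ce^{-cN}\|f\|_{L^\infty}$ at all times. This excludes $\mu>m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Put $U\varphi_j=\wt\varphi_j$ for $j\le J$ and $U\varphi_j=0$ for $j>J$. Let $\Lambda=c\min\{J^{1/n},|\log\eps|\}$ with $c$ small. By (G2), the spaces $\cH_\Lambda$ and $\wt\cH_\Lambda$ have dimension at most $\min\{J,C\Lambda^n\}$. So (a) holds with the constant $C\Lambda^{n/2}\eps$, and (b) and (c) hold with the constant $\eps$. Both constants are at most $e^{-\Lambda}$. Thus $U$ is a $\Lambda$-transplantation, and Theorem~\ref{thm:rigidity} applies.
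\end{proof}

\appendix

\section{Distance functions}

\begin{proof}[Proof of Lemma~\ref{lem:distance}]
We begin with an observation. Suppose that $g_i\to g$ in $C^3$ on a fixed manifold, and that $q$ is an interior point of a minimizing $g$-geodesic ending at $x$. The segment from $q$ to $x$ is then the only minimizer between its endpoints, and these are not conjugate. The geodesic flows converge in $C^2$, and limits of $g_i$-minimizers are $g$-minimizers. By the inverse function theorem, there is a fixed neighbourhood of $(q,x)$ in which, for large $i$, the $g_i$-minimizer is unique and depends smoothly on its endpoints, with convergence in $C^2$. Its final unit velocity is $\nabla_xd_i$. So $d_i$ is smooth on this neighbourhood, and $\nabla_xd_i\to\nabla_xd$ there in $C^2$.

If (i) fails, there are counterexamples with $\delta_0\to0$ and $C\to\infty$. By (G1) we may assume that the metrics and the points converge. In the limit, $q$ is an interior point of a minimizing geodesic from $p$ to $x$. This contradicts the observation.

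If (ii) fails, there are metrics $g_i\to g$ and points $x_i\to x$ and $x_i'\to x'$, with $x_i\ne x_i'$, such that
\begin{equation}\label{eq:fail}
 |d_i(p,x_i)-d_i(p,x_i')|=o\big(d_i(x_i,x_i')\big)\qquad(p\in O).
\end{equation}
Here $O$ is a fixed nonempty open set, which exists because $V_{1/2}$ contains a geodesic ball of a fixed radius. Choose $p\in O\setminus\{x\}$, and let $q\in O$ be an interior point of a minimizing geodesic from $p$ to $x$. By \eqref{eq:fail}, the points $x$ and $x'$ have the same distances to $p$ and to $q$. So $q$ also lies on a minimizing geodesic from $p$ to $x'$. Geodesics do not branch, and hence $x'=x$.

Along a subsequence, the directions from $x_i$ to $x_i'$ converge to a unit vector $v\in T_xM$. By the observation and \eqref{eq:fail}, $v$ is orthogonal to $\nabla_xd(q',x)$ for all $q'$ near $q$. These gradients fill an open subset of the unit sphere of $T_xM$, which is a contradiction.
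\end{proof}

\end{document}
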